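\documentclass{amsart}
\usepackage{amsmath,amssymb,amscd}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\hull}{\operatorname{hull}}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmn}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Coarse median spaces of finite rank are roughly median}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an invariant, roughly median metric on every geodesic coarse median space of finite rank. This answers, in finite rank, a question of Chatterji and Dru\c{t}u.
\end{abstract}

\maketitle

\section{Introduction}

\noindent Coarse median spaces are due to Bowditch \cite{B13}. Hyperbolic groups, finite-dimensional CAT(0) cube complexes and mapping class groups are examples, all of finite rank. A coarse median is an extra piece of structure, which the metric need not detect: think of the coordinatewise median on the euclidean plane. In a \emph{roughly median} space, as defined by Chatterji and Dru\c{t}u \cite{CD}, medians are read off from the metric up to a bounded error. Chatterji and Dru\c{t}u observe that roughly median spaces are coarse median. They leave open whether every coarse median space can be given a roughly median metric, and likewise for groups \cite[\S1.a]{CD}. We show that this can be done, equivariantly, whenever the rank is finite.

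Hyperbolic groups and cocompactly cubulated groups are roughly median, and the class is stable under direct products and relative hyperbolicity \cite{CD}. Mapping class groups are roughly median as well, by pulling back the $\ell^1$--metric along the embeddings of Petyt \cite{P} or Hagen and Petyt \cite{HP} in products of hyperbolic spaces. These embeddings use a colouring hypothesis, which fails for some hierarchically hyperbolic groups \cite{H}. For a general coarse median space of finite rank, Bowditch \cite{B18} and Zeidler \cite{Z} obtain median metrics on the asymptotic cones, where all sublinear errors disappear. Closest to our setting, Haettel, Hoda and Petyt \cite{HHP} use quasi-median functions to build a metric of $\ell^\infty$ type, assuming that intervals are quasi-cubical. We use the same kind of functions, but we need a metric of $\ell^1$ type, and we make no assumption on intervals.

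The construction runs as follows:
\[
\begin{CD}
\text{coarse median space} @>>> \text{median algebra with slabs} @>>> \text{roughly median metric}
\end{CD}
\]
The first arrow is a form of the duality between walls and median algebras \cite{S,R,N,CN}, which Petyt and Zalloum \cite{PZ} have applied to coarse geometry. It makes the median exact. However, it produces infinitely many walls between two points, so distances cannot be found by counting walls. The second arrow is the main point. It replaces counting by a sequence of path metrics, the $k$-th of which is roughly additive on the intervals of rank at most $k$.

We prove the following.

\begin{thmn}
Let $(X,d,\mu)$ be a geodesic coarse median space of finite rank, and let $G$ be a group, possibly trivial, acting uniformly on $X$. Then $X$ has a $G$--invariant, roughly median metric which is quasi-isometric to $d$, and whose medians are at bounded distance from those given by $\mu$.
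\end{thmn}

It follows that a finitely generated group with a coarsely equivariant coarse median of finite rank is roughly median. This covers all hierarchically hyperbolic groups. The theorem is false without the rank hypothesis (Example~\ref{ex:inf}). We do not decide whether a space of infinite rank always has a roughly median metric unrelated to its given median.

Section 2 contains the definitions and a Helly property. Section 3 treats median algebras with slabs, and is independent of coarse geometry. The theorem is proved in Section 4.

\section{Coarse median spaces}

\noindent We refer to \cite{R} for median algebras. Their median operation is denoted by $m$, and their intervals by $[x,y]$. A \emph{halfspace} is a convex set with convex complement. Disjoint convex sets are separated by a halfspace, and a halfspace contains $m(x,y,z)$ exactly when it contains at least two of $x,y,z$. Two halfspaces \emph{cross} if they cut the algebra into four nonempty parts. The \emph{rank} is the supremum of the sizes of pairwise crossing families.

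The \emph{iterated median} $m(a_1,\dots,a_q;z)$ is the last term of the sequence $z_1=a_1$, $z_i=m(z_{i-1},a_i,z)$. It lies in the convex hull of the $a_i$. We record a classical Carath\'eodory bound. Throughout, $n\geq1$.

\begin{lem}\label{cara}
In a median algebra of rank at most $n$, let $c$ belong to the convex hull of a finite set $A$. Then $c=m(a_1,\dots,a_{n+1};c)$ for some $a_i\in A$, not necessarily distinct.
\end{lem}

\begin{proof}
Take $A$ minimal. If $|A|\geq3$, choose for each $a\in A$ a halfspace containing $c$ and missing $A\setminus\{a\}$. It must contain $a$. These halfspaces cross pairwise, so $|A|\leq\max(n,2)$ in all cases. List $A$ as $a_1,\dots,a_{n+1}$. A halfspace containing $c$ contains some $a_i$, hence it contains $m(a_1,\dots,a_{n+1};c)$. So no halfspace separates these two points.
\end{proof}

\begin{defn}[\cite{B13}]
A geodesic space $(X,d)$ with a map $\mu\colon X^3\to X$ is a \emph{coarse median space of rank at most $n$} if there are $\kappa\geq0$ and $h\colon\mathbb N\to[0,\infty)$ such that:

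$\bullet$ $d\big(\mu(a,b,c),\mu(a',b',c')\big)\leq\kappa\big(d(a,a')+d(b,b')+d(c,c')\big)+h(0)$;

$\bullet$ for each $A\subseteq X$ with $1\leq|A|\leq p$ there are a finite median algebra $\Pi$ of rank at most $n$ and maps $\pi\colon A\to\Pi$, $\iota\colon\Pi\to X$ satisfying $d(a,\iota\pi a)\leq h(p)$ and $d\big(\iota m(u,v,w),\mu(\iota u,\iota v,\iota w)\big)\leq h(p)$ for all $a\in A$ and $u,v,w\in\Pi$.

\noindent An action of a group $G$ on the set $X$ is \emph{uniform} if, for some $C\geq 0$ and all $g,u,v,w$,
\[
d(gu,gv)\leq C\big(d(u,v)+1\big),\qquad d\big(g\mu(u,v,w),\mu(gu,gv,gw)\big)\leq C.
\]
\end{defn}

From now on, $X$ is such a space. Each identity valid in median algebras holds in $X$ up to a bounded error, which we indicate by $\approx$.

\begin{defn}[\cite{CD}]
In a metric space with metric $\rho$, put
\[
I_t(x,y)=\{w:\rho(x,w)+\rho(w,y)\leq\rho(x,y)+t\}.
\]
The space is \emph{roughly median} if, for some $t$, the sets $I_t(x,y)\cap I_t(y,z)\cap I_t(z,x)$ are nonempty and uniformly bounded. A group is \emph{roughly median} if it acts properly and cocompactly by isometries on such a space.
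\end{defn}

We fix a nonprincipal ultrafilter on $\mathbb N$, to which limits and the words ``almost all'' refer. Given $x_j\in X$ and $r_j\to\infty$, the asymptotic cone $(X_\infty,d_\infty)$ is the limit of the pointed spaces $(X,d/r_j,x_j)$. We use three known facts.

\begin{itemize}
\item[(F1)] The limit of $\mu$ makes $X_\infty$ a median algebra of rank at most $n$ \cite{B13}. This median is induced by a complete median metric which is bi-Lipschitz equivalent to $d_\infty$ \cite{B18,Z}.
\item[(F2)] Each interval in a median metric space of rank at most $n$ embeds isometrically, hence as a median subalgebra, in $(\R^n,\ell^1)$ \cite{B14,F}. In particular, intervals in $X_\infty$ are compact.
\item[(F3)] If $Y$ is a nonempty closed convex subset of a complete median metric space, then each point $u$ has a \emph{gate} in $Y$: a point of $Y$ lying in $[u,y]$ for all $y\in Y$ \cite{CDH}.
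\end{itemize}

A nonempty set $Y\subseteq X$ is \emph{$K$--quasiconvex} if $d(\mu(a,b,z),Y)\leq K$ for all $a,b\in Y$ and $z\in X$. For any nonempty $Y\subseteq X$, set
\[
\hull(Y)=Y\cup\{\mu(a_1,\dots,a_{n+1};z): a_i\in Y,\ z\in X\}.
\]
The next lemma is a variant of a result of Bowditch \cite{Bhull}.

\begin{lem}\label{hull}
There is a $K$ such that $\hull(Y)$ is $K$--quasiconvex for every nonempty $Y\subseteq X$.
\end{lem}

\begin{proof}
Let $a,b\in\hull(Y)$ and $z\in X$. Let $A$ consist of $z$ and the points used to write $a$ and $b$, so $|A|\leq2n+5$. Take $\Pi,\pi,\iota$ for $A$. Evaluating in $\Pi$ the expression for $\mu(a,b,z)$ gives a point $c$ in the convex hull of $\pi(A\cap Y)$, with $\iota c\approx\mu(a,b,z)$. By Lemma~\ref{cara}, $c=m(\pi a_1,\dots,\pi a_{n+1};c)$ with $a_i\in A\cap Y$. Hence $\iota c\approx\mu(a_1,\dots,a_{n+1};\iota c)\in\hull(Y)$. The errors depend only on $n$, $\kappa$ and $h$.
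\end{proof}

For hierarchically hyperbolic spaces, a Helly property like the following one appears in \cite{HHP}.

\begin{lem}\label{helly}
For each $K$ there is an $R_0$ with the following property. If $\mathcal Y$ is a family of pairwise intersecting $K$--quasiconvex sets, all meeting some bounded set, then some point of $X$ is within $R_0$ of every member of $\mathcal Y$.
\end{lem}

\begin{proof}
Otherwise there are such families $\mathcal Y_j$ for which the finite numbers
\[
r_j=\inf_{x\in X}\ \sup_{Y\in\mathcal Y_j}d(x,Y)
\]
tend to infinity. Choose $x_j$ within $2r_j$ of every member of $\mathcal Y_j$, and form the corresponding cone, with basepoint $o$. Let $\mathcal Y_\infty$ consist of the limits of all sequences $Y_j\in\mathcal Y_j$. Its members are closed and convex, and lie within $d_\infty$--distance $2$ of $o$. They intersect pairwise. Indeed, if $a\in Y_j$ and $a'\in Y_j'$ are within $3r_j$ of $x_j$, and $w\in Y_j\cap Y_j'$, then $\mu(a,a',w)$ is within $O(r_j)$ of $x_j$ and at bounded distance from both sets.

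Let $d'$ be the median metric of (F1), let $r$ bound the $d'$--distances from $o$ to the members of $\mathcal Y_\infty$, and let $\varepsilon>0$. Start with $o_0=o$. If some $Z_i\in\mathcal Y_\infty$ satisfies $d'(o_{i-1},Z_i)>\varepsilon$, let $o_i$ be the gate of $o_{i-1}$ in $Z_i$. We claim that this process stops.

For $l<i$, the point $o_i$ lies between $o_{i-1}$ and any point of $Z_l\cap Z_i$. By induction, $o_i\in Z_1\cap\dots\cap Z_i$, and $o_i\in[o,c]$ for every $c$ in this intersection. In particular $o_{i-1}\in[o,o_i]$, so $d'(o,o_i)\geq i\varepsilon$. Now embed $[o,o_i]$ in $\R^n$, with $o$ at the origin and $o_i$ in the positive orthant. The gates $g_1,\dots,g_i$ of $o$ in $Z_1,\dots,Z_i$ lie in this interval. So does their coordinatewise maximum $g=m(g_1,\dots,g_i;o_i)$. As $g\in[g_l,o_i]\subseteq Z_l$ for all $l\leq i$, we have $o_i\in[o,g]$. Thus $i\varepsilon\leq d'(o,g)\leq nr$, proving the claim.

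Taking $\varepsilon$ small, we find a point $\lim p_j$ within $d_\infty$--distance $\frac12$ of every member of $\mathcal Y_\infty$. But we can choose $Y_j\in\mathcal Y_j$ with $d(p_j,Y_j)\geq\frac34r_j$, a contradiction.
\end{proof}

\section{Median algebras with slabs}

\noindent In this section, $M$ is an arbitrary median algebra, possibly of infinite rank. A slab should be thought of as a thick wall.

\begin{defn}
A \emph{slab} is an ordered pair $S=(S^-,S^+)$ of disjoint halfspaces. It \emph{separates $u$ from $v$} if $u\in S^-$ and $v\in S^+$. Two slabs $S,T$ \emph{cross} if the four sets $S^\pm\cap T^\pm$ are nonempty. A \emph{slab system} is a set of slabs which is closed under exchanging the two sides.

Given a slab system, let $\rk(u,v)$ be the largest number of pairwise crossing slabs of the system that separate $u$ from $v$. Points with $\rk(u,v)=0$ are \emph{adjacent}. The system is \emph{connected} if the resulting graph on $M$ is connected, and then $D$ denotes the graph metric.
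\end{defn}

Fix a connected slab system in which no $n+1$ slabs cross pairwise. Our aim is the following statement.

\begin{prop}\label{abstract}
There is a metric $\rho_M$ on $M$, invariant under all automorphisms preserving the slab system, such that $D\leq\rho_M\leq7^{n-1}D$ and, with $\delta=6\cdot7^{n-1}$:

{\rm(a)} if $z\in[x,y]$, then $\rho_M(x,z)+\rho_M(z,y)\leq\rho_M(x,y)+\delta$;

{\rm(b)} if $w\in I_t(x,y)\cap I_t(y,z)\cap I_t(z,x)$, then $\rho_M\big(w,m(x,y,z)\big)\leq\frac32t+3\delta$.
\end{prop}

Let $W(u,v)$ be the set of all halfspaces that contain $v$ but not $u$. Write $(u',v')\preceq(u,v)$ if $W(u',v')\subseteq W(u,v)$. In that case, a slab separating $u'$ from $v'$ also separates $u$ from $v$, so $\rk(u',v')\leq\rk(u,v)$. Note also that
\begin{equation}\label{diff}
W(x,u)\subseteq W(x,v)\quad\Longrightarrow\quad W(u,v)=W(x,v)\setminus W(x,u).
\end{equation}

\begin{lem}\label{straight}
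Given a sequence $x=u_0,\dots,u_N=y$, there is a sequence $x=x_0,\dots,x_N=y$ such that $(x_{i-1},x_i)\preceq(u_{i-1},u_i)$ and $W(x,x_{i-1})\subseteq W(x,x_i)$ for all $i$.
\end{lem}

\begin{proof}
Put $x_0=x$ and $x_i=m(x_{i-1},u_i,y)$. Then $x_N=y$, and by induction $W(x,x_{i-1})\subseteq W(x,x_i)\subseteq W(x,y)$. A halfspace in $W(x_{i-1},x_i)$ contains $u_i$ and $y$. It cannot contain $u_{i-1}$, for then it would contain $x_{i-1}$.
\end{proof}

Set $\Lambda_k=7^{k-1}$ for $k\geq1$, and define $\lambda_1=1$, $\lambda_{k+1}=6\Lambda_k$. Thus $\Lambda_k=\lambda_1+\dots+\lambda_k$.

\begin{defn}
Put $\rho_0=0$. For $k\geq1$, a \emph{$k$--path} is a sequence $u_0,\dots,u_N$ in $M$ with $\rk(u_{i-1},u_i)\leq k-1$ for all $i$. Its \emph{cost} is
\[
\sum_{i=1}^N\big(\rho_{k-1}(u_{i-1},u_i)+\lambda_k\big).
\]
Let $\rho_k(u,v)$ be the infimum of the costs of the $k$--paths from $u$ to $v$.
\end{defn}

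For $k\geq1$, this is a metric. We have $\rho_1=D$, and $\rho_k\geq\rho_{k-1}$ by the triangle inequality. Paths with one step give
\begin{equation}\label{step}
\rho_k(u,v)\leq\rho_{k-1}(u,v)+\lambda_k\qquad\text{if }\rk(u,v)\leq k-1.
\end{equation}
So adjacent points are at $\rho_k$--distance at most $\Lambda_k$, and $D\leq\rho_k\leq\Lambda_kD$.

For orientation, take $M=\R^2$ with the axis-parallel slabs of width $1$. Then $\rho_1$ is the $\ell^\infty$--metric up to a bounded error. A step of a $2$--path is almost horizontal or almost vertical, and the charge $\lambda_2$ per step removes any gain from cutting corners. So $\rho_2$ is the $\ell^1$--metric up to a bounded error.

\begin{lem}\label{mono}
If $(u',v')\preceq(u,v)$, then $\rho_k(u',v')\leq\rho_k(u,v)$.
\end{lem}

\begin{proof}
The map $g(w)=m(u',v',w)$ sends $u$ to $u'$ and $v$ to $v'$. It satisfies $(gw,gw')\preceq(w,w')$ for all $w,w'$. By induction on $k$, it sends $k$--paths to $k$--paths without increasing the cost.
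\end{proof}

\begin{lem}\label{key}
If $\rk(x,y)\leq k$ and $z\in[x,y]$, then
\[
\rho_k(x,z)+\rho_k(z,y)\leq\rho_k(x,y)+\lambda_{k+1}.
\]
\end{lem}

\begin{proof}
Induction on $k$, the case $k=0$ being trivial. Let $k\geq1$, and consider a $k$--path $x=x_0,\dots,x_N=y$. By Lemmas~\ref{straight} and~\ref{mono}, we may assume, at no extra cost, that the sets $W_i=W(x,x_i)$ increase with $i$. Let $\ell_i$ be the cost of the $i$-th step, and $\ell=\sum\ell_i$. It suffices to show that $\rho_k(x,z)+\rho_k(z,y)\leq\ell+6\Lambda_k$.

Project the path to $[x,z]$ and to $[z,y]$:
\[
p_i=m(x,z,x_i),\qquad q_i=m(z,y,x_i).
\]
With $P=W(x,z)$, we have $W(x,p_i)=W_i\cap P$ and $W(x,q_i)=W_i\cup P$. All the comparisons under $\preceq$ used below follow from these formulas and \eqref{diff}. We make three observations.

First, $(x,p_i)\preceq(x,x_i)$ and $(q_i,y)\preceq(x_i,y)$. Hence
\begin{equation}\label{ends}
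\rho_k(x,p_i)\leq\ell_1+\dots+\ell_i,\qquad\rho_k(q_i,y)\leq\ell_{i+1}+\dots+\ell_N.
\end{equation}

Second, the point $z_i=m(x_{i-1},x_i,z)\in[x_{i-1},x_i]$ satisfies
\[
W(x_{i-1},z_i)=W(p_{i-1},p_i),\qquad W(z_i,x_i)=W(q_{i-1},q_i).
\]
So the pairs $(p_{i-1},p_i)$ and $(q_{i-1},q_i)$ have rank at most $k-1$. Lemma~\ref{mono} and the induction hypothesis give
\begin{equation}\label{split}
\rho_{k-1}(p_{i-1},p_i)+\rho_{k-1}(q_{i-1},q_i)\leq\rho_{k-1}(x_{i-1},x_i)+\lambda_k=\ell_i.
\end{equation}

Third, $W(p_i,z)=W(x_i,q_i)=P\setminus W_i$ and $W(z,q_i)=W(p_i,x_i)=W_i\setminus P$. Therefore every slab separating $p_i$ from $z$ crosses every slab separating $z$ from $q_i$, the four corners being occupied by $p_i,z,q_i,x_i$. All these slabs separate $x$ from $y$, so
\begin{equation}\label{ranks}
\rk(p_i,z)+\rk(z,q_i)\leq k.
\end{equation}

Let $r$ be the last index with $\rk(z,q_r)=0$, and let $s$ be the first index with $\rk(p_s,z)=0$. They exist because $q_0=z=p_N$. If $s\leq r$, then $z$ is adjacent to both $p_s$ and $q_s$, and \eqref{ends} gives $\rho_k(x,z)+\rho_k(z,y)\leq\ell+2\Lambda_k$.

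Suppose that $r<s$. By \eqref{ranks} and the choice of $r$ and $s$,
\[
\rk(p_{r+1},p_s)\leq\rk(p_{r+1},z)\leq k-1,\qquad \rk(q_r,q_{s-1})\leq\rk(z,q_{s-1})\leq k-1.
\]
Thus the middle portion of each projected path can be covered in two steps: $p_r,p_{r+1},p_s$ and $q_r,q_{s-1},q_s$ are $k$--paths. Using the triangle inequality for $\rho_{k-1}$, we obtain
\begin{align*}
\rho_k(p_r,z)&\leq\sum_{r<i\leq s}\rho_{k-1}(p_{i-1},p_i)+2\lambda_k+\Lambda_k,\\
\rho_k(z,q_s)&\leq\sum_{r<i\leq s}\rho_{k-1}(q_{i-1},q_i)+2\lambda_k+\Lambda_k.
\end{align*}
Add these, apply \eqref{split}, and use \eqref{ends} for $\rho_k(x,p_r)$ and $\rho_k(q_s,y)$. The result is
\[
\rho_k(x,z)+\rho_k(z,y)\leq\ell+4\lambda_k+2\Lambda_k\leq\ell+6\Lambda_k.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{abstract}]
Take $\rho_M=\rho_n$. Invariance is clear from the definition, and (a) is Lemma~\ref{key} for $k=n$.

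For (b), let $w_1=m(x,y,w)$. It lies in $[x,w]$ and in $[w,y]$, so (a) gives
\[
\rho_M(x,y)+t\geq\rho_M(x,w)+\rho_M(w,y)\geq\rho_M(x,y)+2\rho_M(w,w_1)-2\delta.
\]
Hence $w$ is within $\frac t2+\delta$ of $m(x,y,w)$, and likewise of $m(y,z,w)$ and $m(z,x,w)$. Put $w_2=m(y,z,w_1)$ and $w_3=m(z,x,w_2)$. A halfspace containing two of $x,y,z$ contains $w_3$, so $w_3=m(x,y,z)$. The majority rule for halfspaces also shows that
\[
(w_1,w_2)\preceq\big(w,m(y,z,w)\big),\qquad(w_2,w_3)\preceq\big(w,m(z,x,w)\big).
\]
By Lemma~\ref{mono}, each step of $w,w_1,w_2,w_3$ has length at most $\frac t2+\delta$.
\end{proof}

\section{From coarse medians to rough medians}

\noindent Here is the precise form of the main result.

\begin{thm}\label{main}
Let $(X,d,\mu)$ be a geodesic coarse median space of finite rank, with a uniform action of a group $G$. There are a $G$--invariant metric $\rho$ on $X$ and a constant $c$ such that, for all $x,y,z\in X$ and $t\geq0$, with the sets $I_t$ taken with respect to $\rho$:

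{\rm(a)} $d(x,y)/c\leq\rho(x,y)\leq c\,d(x,y)+c$;

{\rm(b)} $\mu(x,y,z)\in I_c(x,y)\cap I_c(y,z)\cap I_c(z,x)$;

{\rm(c)} every point of $I_t(x,y)\cap I_t(y,z)\cap I_t(z,x)$ is within $\rho$--distance $\frac32t+c$ of $\mu(x,y,z)$.
\end{thm}

\noindent The plan is to cut $X$ along the level sets of functions that almost preserve medians, and to pass to the median algebra dual to these walls. The functions are a normalised version of the contractions of \cite{HHP}.

\begin{defn}
A function $f\colon X\to\R$ is a \emph{gauge} if it satisfies:

$\bullet$ $|f(u)-f(v)|\leq1$ whenever $d(u,v)\leq1$;

$\bullet$ $\big|f(\mu(u,v,w))-m\big(f(u),f(v),f(w)\big)\big|\leq1$ for all $u,v,w$.
\end{defn}

As $X$ is geodesic, a gauge satisfies $|f(u)-f(v)|\leq d(u,v)+1$. We first check that there are enough gauges.

\begin{lem}\label{sep}
For each $B$ there is an $R$ such that, whenever $d(x,y)\geq R$, some gauge $f$ satisfies $f(y)-f(x)\geq B$.
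\end{lem}

\begin{proof}
Otherwise there are pairs $x_j,y_j$ admitting no such gauge, with $r_j=d(x_j,y_j)\to\infty$. In the corresponding cone, let $I$ be the interval between the distinct points $x=\lim x_j$ and $y=\lim y_j$. By (F2), $I$ is compact, and a multiple of one of its coordinates is a continuous median morphism $\varphi\colon I\to\R$ with $\varphi(y)-\varphi(x)=1$. Let $\varepsilon>0$. Choose $\eta>0$ so that $\varphi$ varies by at most $\varepsilon$ between points at $d_\infty$--distance at most $\eta$. Choose a finite $\eta$--dense set $F\subseteq I$, and represent each $a\in F$ by a sequence $(a_j)$.

Put $g_j(u)=\mu(x_j,y_j,u)$. These maps are coarsely Lipschitz, and
\[
d(x_j,g_j(u))=O(r_j),\quad g_j(g_j(u))\approx g_j(u),\quad g_j(\mu(u,v,w))\approx\mu(g_ju,g_jv,g_jw),
\]
uniformly in $j,u,v,w$. So $\lim g_j(u_j)$ exists and lies in $I$ for every sequence $(u_j)$ in $X$. Define $f_j(u)=\varphi(a)$, where $a\in F$ is chosen with $a_j$ nearest to $g_j(u)$. Then every sequence $(u_j)$ satisfies
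\begin{equation}\label{approx}
\big|f_j(u_j)-\varphi\big(\lim g_j(u_j)\big)\big|\leq\varepsilon\qquad\text{for almost all }j.
\end{equation}

We claim that $f_j/3\varepsilon$ is a gauge for almost all $j$. If not, one of the two conditions fails for almost all $j$, and we choose witnesses. If $d(u_j,v_j)\leq1$, then $g_j(u_j)$ and $g_j(v_j)$ have the same limit, so \eqref{approx} gives $|f_j(u_j)-f_j(v_j)|\leq2\varepsilon$ for almost all $j$. For triples $u_j,v_j,w_j$, the limit of $g_j(\mu(u_j,v_j,w_j))$ is the median of the three limits. Since $\varphi$ preserves medians, \eqref{approx} again bounds the error by $2\varepsilon$. This proves the claim.

Finally, $f_j(y_j)-f_j(x_j)\geq1-2\varepsilon$ for almost all $j$. Choosing $\varepsilon$ with $(1-2\varepsilon)/3\varepsilon\geq B$ gives a contradiction.
\end{proof}

Let $\F$ be the set of functions $f$ such that $f\circ g$ is a gauge for every $g\in G$. It is closed under $f\mapsto-f$ and under precomposition with $G$. If $C$ is the constant of the action, then $f/(2C+2)\in\F$ for every gauge $f$. So Lemma~\ref{sep} holds with $f\in\F$.

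Give $\R^\F$ the coordinatewise median. For $x\in X$, define $\hat x\in\R^\F$ by $\hat x(f)=f(x)$, and let $M$ be the median subalgebra generated by $\{\hat x:x\in X\}$. Each $\omega\in M$ orients the walls $\{f\leq t\}\sqcup\{f>t\}$ of $X$, according to the position of $\omega(f)$. In these terms, $M$ is the median algebra generated by the principal ultrafilters, as in \cite[\S4]{N}. The group $G$ acts on $M$ by permuting coordinates, and $x\mapsto\hat x$ is equivariant. Note that $\omega(-f)=-\omega(f)$ for all $\omega\in M$.

A union of two convex sets is closed under medians. Taking complements, we obtain:
\begin{equation}\label{gen}
\parbox{0.82\textwidth}{If two halfspaces of $M$ contain a point $\omega$, and $\omega$ lies in the subalgebra generated by $\{\hat x:x\in A\}$, then they both contain $\hat x$ for some $x\in A$.}
\end{equation}

\begin{lem}\label{dense}
There is an $E$ such that, for each $\omega\in M$, some $x\in X$ satisfies $|f(x)-\omega(f)|\leq E$ for all $f\in\F$.
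\end{lem}

\begin{proof}
The point $\omega$ is generated by finitely many of the points $\hat x$. So \eqref{gen} shows that the sets $Y_f=\{u\in X:f(u)\geq\omega(f)\}$, for $f\in\F$, intersect pairwise and all meet a fixed finite set. By Lemmas~\ref{hull} and~\ref{helly}, some $x\in X$ is within $R_0$ of every $\hull(Y_f)$, where $R_0$ does not depend on $\omega$. An iterated median of $n+1$ points involves $n$ medians, so $f\geq\omega(f)-n$ on $\hull(Y_f)$. Hence $f(x)\geq\omega(f)-n-R_0-1$. Applying this to $-f$ as well, we may take $E=n+R_0+1$.
\end{proof}

Put $h_0=h(2n(n+1))$, and fix $L>\max\{E,\ 2(n+1)(h_0+2)\}$. Equip $M$ with the $G$--invariant slab system
\[
S_{f,t}=\big(\{\omega:\omega(f)\leq t\},\ \{\omega:\omega(f)\geq t+L\}\big),\qquad f\in\F,\ t\in\R.
\]
Two points $\omega,\omega'$ are adjacent exactly when $|\omega(f)-\omega'(f)|<L$ for all $f\in\F$.

\begin{lem}\label{rank}
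No $n+1$ of these slabs cross pairwise.
\end{lem}

\begin{proof}
Suppose that $S_{f_i,t_i}$, for $0\leq i\leq n$, cross pairwise. By \eqref{gen}, each of the four corners of each pair contains a point $\hat x$. Collect these points $x$ in a set $A$, so $|A|\leq2n(n+1)$, and take $\Pi,\pi,\iota$ for $A$. The function $f_i\circ\iota$ preserves medians up to $h_0+2$, and $|f_i(\iota\pi a)-f_i(a)|\leq h_0+1$ for $a\in A$.

Let $A_i^-=A\cap\{f_i\leq t_i\}$ and $A_i^+=A\cap\{f_i\geq t_i+L\}$. By Lemma~\ref{cara}, the function $f_i\circ\iota$ is at most $t_i+(n+1)(h_0+2)$ on the convex hull of $\pi(A_i^-)$. Likewise, it is at least $t_i+L-(n+1)(h_0+2)$ on the convex hull of $\pi(A_i^+)$. The two hulls are therefore disjoint, and a halfspace of $\Pi$ separates them. These $n+1$ halfspaces cross pairwise, contradicting the bound on the rank of $\Pi$.
\end{proof}

\begin{lem}\label{qi}
The slab system is connected, and there is an $R>0$ such that
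\[
d(x,y)/R-1\leq D(\hat x,\hat y)\leq d(x,y)+1\qquad\text{for all }x,y\in X.
\]
\end{lem}

\begin{proof}
If $d(x,y)\leq1$, then $\hat x$ and $\hat y$ are adjacent. This gives the upper bound. By Lemma~\ref{dense}, every point of $M$ is adjacent to some $\hat x$, so the system is connected.

By Lemma~\ref{sep}, choose $R$ so that any two points at distance at least $R$ differ by at least $L+2E$ under some $f\in\F$. Given a path in $M$ from $\hat x$ to $\hat y$, replace its inner vertices by the points of $X$ supplied by Lemma~\ref{dense}. Consecutive points then differ by less than $L+2E$ under every $f\in\F$, so they are less than $R$ apart. Hence $d(x,y)\leq R\max\{D(\hat x,\hat y),1\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemmas~\ref{rank} and~\ref{qi}, Proposition~\ref{abstract} applies to $M$. Define
\[
\rho(x,y)=\rho_M(\hat x,\hat y)+1\quad\text{for }x\neq y,\qquad\rho(x,x)=0.
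\]
This is a $G$--invariant metric, and (a) follows from Lemma~\ref{qi}. By the definition of a gauge, the image of $\mu(x,y,z)$ in $M$ is adjacent to $m(\hat x,\hat y,\hat z)$. These two points are therefore at $\rho_M$--distance at most $7^{n-1}$. So (b) and (c) follow from the two parts of Proposition~\ref{abstract}.
\end{proof}

The metric $\rho$ is also roughly geodesic. Indeed, join $\hat x$ to $\hat y$ by successively adjacent points, and apply Lemma~\ref{straight}. In the resulting sequence, $x_i\in[x_0,x_j]$ for $i\leq j$. Moving back to $X$ by Lemma~\ref{dense} gives a sequence from $x$ to $y$ with bounded steps, along which $\rho$ is additive up to a bounded error.

We now turn to groups. A coarse median on a Cayley graph is \emph{coarsely equivariant} if the action by left translations is uniform.

\begin{cor}
A finitely generated group with a coarsely equivariant coarse median of finite rank is roughly median. In particular, every hierarchically hyperbolic group is roughly median.
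\end{cor}

\begin{proof}
Apply Theorem~\ref{main} to the Cayley graph, and restrict $\rho$ to the vertex set $G$. Every point is at bounded $\rho$--distance from a vertex, so $(G,\rho)$ is roughly median. Its balls are finite, and $G$ acts on it freely and transitively by isometries.

A hierarchically hyperbolic group has a coarse median of finite rank, characterised up to a bounded error by its projections to the associated hyperbolic spaces \cite[\S7]{BHS}. The group permutes these projections, so the coarse median is coarsely equivariant.
\end{proof}

\begin{ex}\label{ex:inf}
The rank hypothesis in Theorem~\ref{main} is needed. Take $X=\ell^\infty$ with the coordinatewise median. Finite sets generate finite subalgebras, so $X$ satisfies the coarse median axioms, except for the bound on the rank. Suppose that a metric $\rho$ satisfies (a) and (b). Put $u_i=t(e_1+\dots+e_i)$, where $e_1,e_2,\dots$ are the coordinate vectors. Since $u_{i-1}=\mu(0,u_i,u_{i-1})$, we get
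\[
ct+c\geq\rho(0,u_N)\geq\sum_{i=1}^N\big(\rho(u_{i-1},u_i)-c\big)\geq N(t/c-c).
\]
For $t>c^2$, this fails when $N$ is large.
\end{ex}

\end{document}
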